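\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newcommand{\IN}{{\mathbb N}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\IE}{{\mathbb E}}
\DeclareMathOperator{\IP}{{\mathbb P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cspan}{\overline{span}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollaryint}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
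\numberwithin{equation}{section}

\title[Return probabilities and Euclidean actions]{Groups of exponential growth with the slowest decay of return probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Varopoulos, the return probability of a random walk on a group of exponential growth is at most $\exp(-cn^{1/3})$. We show that if this bound is attained, up to the constant and even along a subsequence, then a finite index subgroup maps onto $\IZ$. In particular the group is neither simple nor torsion. More precisely, each of its subgroups of exponential growth has unbounded orbits in some isometric action of the group on a Euclidean space. As an application, every finitely generated amenable group of finite Assouad--Nagata dimension has a virtually metabelian quotient whose kernel is locally of subexponential growth. This answers a question of Erschler and Mitrofanov for all groups without subgroups of intermediate growth. Both results follow from a strengthening of the Coulhon--Saloff-Coste inequality.
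\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Convention}
In this paper $G$ is an infinite finitely generated group, and $\mu$ is a symmetric probability measure whose support is finite and generates $G$. We write $X_n$ for the position of the random walk $(G,\mu)$ at time $n$, and $|\cdot|_G$ and $B_G(r)$ for the word length and the balls defined by $\supp\mu$. A finitely generated subgroup $H$ always carries its own word length $|\cdot|_H$, with balls $B_H(r)$. Hilbert spaces are real. A \emph{Euclidean action} is an action by affine isometries on a finite-dimensional Hilbert space. The group $G$ acts on $\ell_2(G)$ by $(gf)(x)=f(g^{-1}x)$, and we put
\[
\cE(f)=\frac12\sum_s\mu(s)\|sf-f\|^2,\qquad
V(r)=\min\bigl\{|\supp f| : f\neq0,\ \cE(f)\le r^{-2}\|f\|^2\bigr\}.
\]
Thus $V$ is the $\ell_2$-version of the F{\o}lner function. It is finite for all $r$ exactly when $G$ is amenable.

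\subsection*{Formulation of the results}
Varopoulos \cite{Var} proved that on a group of exponential growth one has $\mu^{*2n}(e)\le\exp(-cn^{1/3})$ for some $c>0$; see also \cite{HSC}. A matching lower bound holds for polycyclic groups \cite{Al}, for solvable Baumslag--Solitar groups and lamplighter groups over $\IZ$ \cite{CGP}, and for solvable groups of finite rank \cite{KL}. In each case the lower bound is obtained from the algebraic structure of the group. The walk is confined in a virtually abelian quotient, and this traps it in a small set. Our main result goes in the opposite direction and recovers such a quotient from the return probability.

\begin{maintheorem}\label{thm:A}
Suppose that $\mu^{*2n}(e)\ge\exp(-Cn^{1/3})$ for some $C$ and infinitely many $n$. Then for every finitely generated subgroup $H\le G$ of exponential growth there is a Euclidean action of $G$ in which $H$ has no fixed point.

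In particular, if $G$ has exponential growth, then a finite index subgroup of $G$ maps onto $\IZ$.
\end{maintheorem}

Hence $n^{-1/3}\log\mu^{*2n}(e)\to-\infty$ for every simple group and every torsion group of exponential growth. The passage to a finite index subgroup is needed, as the lamplighter group over the infinite dihedral group shows.

Finding a virtual homomorphism onto $\IZ$ is the main step in Gromov's theorem \cite{Gro}. Shalom \cite{Sh} showed that every infinite finitely generated amenable group with his property $H_{\mathrm{FD}}$ has one, and Ozawa \cite{Oz} reproved Gromov's theorem in this way. The closest earlier result to Theorem~\ref{thm:A}, and our starting point, is due to Erschler and Ozawa \cite[Corollary 2.5]{EO}. They obtain $H_{\mathrm{FD}}$ when $\mu^{*n}$ and $\mu^{*(1+\delta)n}$ are not asymptotically singular, and also when $\limsup_n\IP(|X_n|_G\le\ve\sqrt n)>0$ for every $\ve>0$. Erschler and Zheng \cite{EZ} deduced the latter condition from the following one:
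\begin{equation}\tag{$*$}\label{eq:star}
\liminf_{r\to\infty}\ r^2\min\bigl\{\cE(f):\|f\|=1,\ \supp f\subset B_G(r)\bigr\}<\infty .
\end{equation}
Condition \eqref{eq:star} controls the \emph{diameter} of the support of an almost invariant vector. A lower bound on the return probability controls only its \emph{cardinality}, and is not known to imply any of these conditions.

Erschler and Mitrofanov \cite{EM} proved that amenable groups of finite Assouad--Nagata dimension satisfy \eqref{eq:star}. They ask whether all such groups are elementary amenable \cite[Question A]{EM}, and point out that it is difficult to say anything about the kernel of the resulting homomorphism onto $\IZ$. The statement about subgroups in Theorem~\ref{thm:A} is what gives control of kernels.

\begin{maintheorem}\label{thm:B}
Suppose that $G$ is amenable and has finite Assouad--Nagata dimension, or more generally that $G$ satisfies \eqref{eq:star}. Then $G$ has a normal subgroup $N$ such that $G/N$ is virtually metabelian and every finitely generated subgroup of $N$ has subexponential growth.

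Consequently, $G$ is elementary amenable if and only if it has no subgroup of intermediate growth.
\end{maintheorem}

Bounds on cardinality, unlike bounds on diameter, survive distortion. This gives the following corollary. Recall that a map between graphs is \emph{regular} if it is Lipschitz and its fibers have bounded cardinality. Coarse embeddings of Cayley graphs are regular.

\begin{corollaryint}
Suppose that $G$ is amenable, has exponential growth, and admits a regular map to a connected graph of bounded degree and finite Assouad--Nagata dimension. Then a finite index subgroup of $G$ maps onto $\IZ$.
\end{corollaryint}

The target can be, for instance, a finite product of trees of bounded degree \cite{LS}, or a cocompact lattice in a connected Lie group \cite{HP}.

All of this follows from one inequality. The bound of Varopoulos is a consequence of the Coulhon--Saloff-Coste inequality \cite{CSC}, whose $\ell_2$-form reads $|B_G(cr)|\le2V(r)$ for a small constant $c$. We show that, on the logarithmic scale, only a Euclidean action can prevent this constant from being arbitrarily large.

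\begin{maintheorem}\label{thm:C}
Let $G$ be amenable, and let $H$ be a finitely generated subgroup which has a fixed point in every Euclidean action of $G$. Then for every $K>0$
\[
\limsup_{r\to\infty}\frac{\log|B_H(Kr)|}{\log V(r)}\le1 .
\]
\end{maintheorem}

Here is the plan of the proof. Let $f$ attain the minimum in the definition of $V(r)$. We cut a random element of $B_H(Kr)$ into pieces of length $\ve r$. Each piece moves $f$ by about $\ve$, which is too much, because there are about $K/\ve$ pieces. In Section~\ref{sec:cocycle} we find a class of vectors against which the displacement is only $O(\ve^2)$. This allows us to insert, between the pieces, products $x'^{-1}x$ of independent copies of suitable random elements, in such a way that the whole product keeps a positive correlation with $f$. In Section~\ref{sec:random} we make correlations of this kind almost deterministic. The product then lies, with high probability, in a set of size $O(V(r))$. In Section~\ref{sec:proof} an entropy inequality removes the insertions. Theorems~\ref{thm:A} and~\ref{thm:B} and the Corollary are deduced in Section~\ref{sec:appl}.

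We use the ultralimit cocycle and its splitting into finite-dimensional and weakly mixing parts as in \cite{Sh,Oz,EO}. Section~\ref{sec:random} relies on the energy increment argument familiar from regularity lemmas. The last step is a variant of the entropic Ruzsa triangle inequality \cite{Ru,Tao}, and its use of generic products is close in spirit to Hrushovski's stabilizer theorem \cite{Hr}.

We do not settle the case of intermediate growth. Groups of growth at most $\exp(\sqrt r)$ satisfy $\mu^{*2n}(e)\ge\exp(-Cn^{1/3})$ \cite{CGP}. Removing the growth assumption from the last sentence of Theorem~\ref{thm:A} would therefore show that no such group is simple, which is an open case of Grigorchuk's gap conjecture \cite{Gri}.

\section{The ultralimit cocycle and its finite-dimensional part}\label{sec:cocycle}

In Sections~\ref{sec:cocycle}--\ref{sec:proof}, $G$ and $H$ are as in Theorem~\ref{thm:C}. Fix a sequence $r_n\to\infty$ and put $V_n=V(r_n)$. Since $\cE(|f|)\le\cE(f)$, there are unit vectors $f_n\ge0$ with $|\supp f_n|=V_n$ and $\cE(f_n)\le r_n^{-2}$. By the triangle inequality there is a constant $c>0$ such that
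\begin{equation}\label{eq:lip}
\|hf_n-f_n\|\le c\,|h|_H/r_n\qquad(h\in H).
\end{equation}
The numbers $\ip{gf_n,f_n}$, $g\in G$, are non-negative and their sum is $\|f_n\|_1^2\le V_n$. Hence
\begin{equation}\label{eq:trap}
|\{g\in G:\ip{gf_n,f_n}\ge\kappa\}|\le V_n/\kappa\qquad(\kappa>0).
\end{equation}
Taking $\kappa=1/2$ we get
\begin{equation}\label{eq:csc}
|B_H(r_n/c)|\le2V_n .
\end{equation}
Inequalities \eqref{eq:lip} and \eqref{eq:csc} also hold for $G$ in place of $H$, with another constant. In particular $V_n\to\infty$.

Fix a non-principal ultrafilter $U$ on $\IN$, and let $\cH$ be the ultrapower of $\ell_2(G)$. Its vectors are classes $\xi=[\xi_n]$ of bounded sequences, and $\ip{\xi,\eta}=\lim_U\ip{\xi_n,\eta_n}$. The pointwise minimum and maximum of functions induce lattice operations $\wedge$ and $\vee$ on $\cH$. We call an operator \emph{monotone} if it preserves the cone of non-negative vectors. This cone is closed and convex, so weak limits of monotone operators are monotone. For $\xi,\eta\ge0$ we have $\|\xi\wedge\eta\|^2\le\ip{\xi,\eta}=\ip{\xi\wedge\eta,\xi\vee\eta}$, and so
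\begin{equation}\label{eq:lattice}
\ip{\xi,\eta}>0\iff\xi\wedge\eta\ne0 .
\end{equation}

The group $\cG=G^{\IN}$ of all sequences acts on $\cH$ by monotone orthogonal operators. We identify $G$ with the subgroup of constant sequences, and put
\[
\cB(\ve)=\{(h_n)\in\cG : h_n\in B_H(\ve r_n)\text{ for all }n\}.
\]
The unit vector $f=[f_n]\ge0$ is $G$-invariant, and $\|hf-f\|\le c\ve$ for $h\in\cB(\ve)$. Let $\Pi$ be the orthogonal projection onto the closed span of the finite-dimensional $G$-invariant subspaces of $\cH$. It commutes with $G$, and $\Pi f=f$. The next lemma is a case of the Jacobs--de Leeuw--Glicksberg theorem \cite{dLG}. We include the short proof.

\begin{lemma}\label{lem:Pi}
The projection $\Pi$ belongs to the closure of $G$ in the weak operator topology. In particular it is monotone.
\end{lemma}

\begin{proof}
Take a finite-dimensional invariant subspace $F$, a finite set $\Xi\subset\ker\Pi$ and $\delta>0$. Put $D=\{g\in G:\|g|_F-1\|<\delta\}$. It suffices to find $g'\in D$ with $|\ip{g'\xi,\eta}|<\delta$ for all $\xi,\eta\in\Xi$. By compactness of the orthogonal group of $F$, we have $G=TD$ for a finite set $T\ni e$. Let $w=\sum_{\xi\in T\Xi}\xi\otimes\xi$.

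Since $\ker\Pi$ has no non-zero finite-dimensional invariant subspace, its tensor square has no non-zero invariant vector. So the vector of least norm in the closed convex hull of the orbit of $w$ is zero. Hence for some $g\in G$ we have
\[
\sum_{\xi,\eta\in T\Xi}\ip{g\xi,\eta}^2=\ip{(g\otimes g)w,w}<\delta^2 .
\]
Write $g=tg'$ with $t\in T$ and $g'\in D$. Then $\ip{g'\xi,\eta}=\ip{g\xi,t\eta}$, so $g'$ is as required.
\end{proof}

The assumption on $H$ is used only in the following lemma.

\begin{lemma}\label{lem:key}
Let $E$ be an orthogonal projection on $\cH$ which commutes with $a^{-1}\Pi a$ for every $a\in\cG$. Then
\[
|\ip{hf-f,Ef}|\le c^2\ve^2\qquad\text{for all }h\in\cB(\ve).
\]
\end{lemma}

\begin{proof}
Put $u=Ef=[u_n]$. For $a\in\cB(\ve)$ we have
\begin{equation}\label{eq:nearPi}
\|(1-\Pi)au\|=\|E(1-a^{-1}\Pi a)f\|\le\|(1-\Pi)(af-f)\|\le c\ve .
\end{equation}
The formula $b(g)=[r_n(gf_n-f_n)]$ defines a cocycle $b\colon G\to\cH$, that is, $b(gg')=b(g)+gb(g')$. By \eqref{eq:lip}, $\|b(s)\|\le c|s|_H$ for $s\in H$.

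Let $\delta>0$. There is a finite-dimensional $G$-invariant subspace, with projection $P$, such that $\|(\Pi-P)b(s)\|\le\delta$ for the generators $s$ of $H$. As $(\Pi-P)b$ is a cocycle, $\|(\Pi-P)b(s)\|\le\delta|s|_H$ for all $s\in H$. The cocycle $Pb$ is an orbit map of a Euclidean action of $G$, so it is bounded on $H$. We can thus fix an integer $\ell\ge1$ such that $\|\Pi b(s)\|\le2\delta\ell$ for all $s\in B_H(\ell)$. Together with \eqref{eq:nearPi} this gives
\begin{equation}\label{eq:step}
|\ip{b(s),au}|\le2\delta\ell+c^2\ve\ell\qquad(s\in B_H(\ell),\ a\in\cB(\ve)).
\end{equation}

Now let $h=(h_n)\in\cB(\ve)$. Cutting a geodesic, write $h_n=s_1\cdots s_k$ with $s_j\in B_H(\ell)$ and $1\le k\le\ve r_n/\ell+1$. Then
\[
\ip{h_nf_n-f_n,u_n}=\sum_{j=1}^k\ip{s_jf_n-f_n,\,(s_1\cdots s_{j-1})^{-1}u_n}.
\]
For each $n$ choose an index $j$ for which the term is largest in absolute value, and put $a_n=(s_1\cdots s_{j-1})^{-1}$. Then $a=(a_n)\in\cB(\ve)$. Since $B_H(\ell)$ is finite, the corresponding element $s_j$ equals a fixed $s$ for $U$-most $n$. By \eqref{eq:step},
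\[
|\ip{hf-f,u}|\le\frac\ve\ell\,|\ip{b(s),au}|\le2\delta\ve+c^2\ve^2 .
\]
It remains to let $\delta\to0$.
\end{proof}

\section{Random elements and their weak limits}\label{sec:random}

A \emph{random element} is a sequence $x=(x_n)$ of $G$-valued random variables, each taking finitely many values. Its \emph{mean} is the monotone contraction $\overline x$ of $\cH$ given by $\overline x[\xi_n]=[\IE x_n\xi_n]$. The mean of $x^{-1}$ is $\overline x^{\,*}$. For an operator $Q$ on $\cH$ and $\xi\in\cH$ we put
\[
\Delta(x,Q;\xi)=\lim_U\ \sup_{\eta\in\ell_2(G),\,\|\eta\|\le1}\IE\bigl|\ip{x_n\xi_n-(Q\xi)_n,\eta}\bigr| .
\]
This does not depend on the sequences chosen to represent $\xi$ and $Q\xi$. If $x$ and $x'$ are independent, then
\begin{equation}\label{eq:product}
\Delta(x'x,Q'Q;\xi)\le\Delta(x,Q;\xi)+\Delta(x',Q';Q\xi).
\end{equation}
To see this, write $x'x\xi-Q'Q\xi=x'(x\xi-Q\xi)+(x'-Q')Q\xi$. In the first term, condition on $x'_n$ and use $x_n'^{-1}\eta$ as the test vector.

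From now on $\Xi$ denotes a finite subset of the unit ball of $\cH$. We say that $x$ \emph{$(\Xi,\delta)$-imitates} $Q$ if $\Delta(x,Q;\xi)\le\delta$ and $\Delta(x^{-1},Q^*;\xi)\le\delta$ for all $\xi\in\Xi$.

\begin{lemma}\label{lem:mix}
Let $(x^\alpha_1,\dots,x^\alpha_m)$ be a net of tuples of random elements such that $\overline{x^\alpha_i}\to Q_i$ in the weak operator topology. Assume that for all $\Xi$ and $\delta>0$, eventually $x_i^\alpha$ $(\Xi,\delta)$-imitates its own mean for each $i$. Then for all $\Xi$ and $\delta>0$ there are indices $\alpha_1,\dots,\alpha_N$ with the following property. If $k$ is an independent uniform element of $\{1,\dots,N\}$, then $x_i^{\alpha_k}$ $(\Xi,\delta)$-imitates $Q_i$ for each $i$.
\end{lemma}

\begin{proof}
Take $N\ge20/\delta^2$. Consider the finitely many nets $v^\alpha$ of the form $(\overline{x^\alpha_i}-Q_i)\xi$ or $(\overline{x^\alpha_i}-Q_i)^*\xi$, with $\xi\in\Xi$. They tend weakly to $0$ and have norm at most $2$. So we can choose $\alpha_1,\dots,\alpha_N$ one after another in such a way that each $x_i^{\alpha_k}$ $(\Xi,\delta/2)$-imitates its mean, and $|\ip{v^{\alpha_j},v^{\alpha_k}}|\le1/N$ for $j\ne k$ in each of these nets. For the mixture, each of the quantities $\Delta$ to be estimated is then at most
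\[
\frac\delta2+\frac1N\max_{\pm}\Bigl\|\sum_{k=1}^N\pm v^{\alpha_k}\Bigr\|\le\frac\delta2+\sqrt{5/N}\le\delta .\qedhere
\]
\end{proof}

Applying this to a net of deterministic elements of $G$ given by Lemma~\ref{lem:Pi}, we obtain

\begin{corollary}\label{cor:Pi}
For all $\Xi$ and $\delta>0$ there is a random element $y$ which $(\Xi,\delta)$-imitates $\Pi$ and such that the law of $y_n$ does not depend on $n$.
\end{corollary}

Let $\Omega_n$ be non-empty finite sets. We call a sequence $\omega=(\omega_n)$ of $\Omega_n$-valued random variables \emph{spread} if
\[
\lim_U\ |\Omega_n|\max_{z\in\Omega_n}\IP(\omega_n=z)<\infty .
\]
This property is preserved by finite mixtures, and by conditioning on events whose probabilities have a positive limit along $U$.

\begin{lemma}\label{lem:pieces}
Suppose that for each $n$ we are given maps $g_1,\dots,g_m\colon\Omega_n\to G$. Then there are contractions $Q_1,\dots,Q_m$ of $\cH$ such that
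\begin{enumerate}
\item each $Q_i$ is a weak limit of means of random elements of the form $g_i(\omega)$, so that $Q_i$ and $Q_i^*$ are monotone;
\item for all $\Xi$ and $\delta>0$ there is a spread $\omega$ such that $g_i(\omega)$ $(\Xi,\delta)$-imitates $Q_i$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\Xi$ and $\delta$. The function
\[
\Psi(\omega)=\sum_{i=1}^m\sum_{\xi\in\Xi}\Bigl(\|\overline{g_i(\omega)}\,\xi\|^2+\|\overline{g_i(\omega)}^{\,*}\xi\|^2\Bigr)
\]
is bounded. Choose a spread $\omega$ at which it is within $\delta^2$ of its supremum over spread sequences. We claim that each $g_i(\omega)$ $(\Xi,\delta)$-imitates its own mean.

Let $x=g_i(\omega)^{\pm1}$, let $\xi\in\Xi$, and let $\eta_n$ be any vectors of norm at most $1$. Put $\zeta_n=\ip{x_n\xi_n-\IE x_n\xi_n,\eta_n}$. We have to show that $\lim_U\IE|\zeta_n|\le\delta$. Let $p=\lim_U\IP(\zeta_n>0)$. The variables $\zeta_n$ are centered and uniformly bounded, so there is nothing to prove if $p$ is $0$ or $1$. Otherwise let $\omega'$ and $\omega''$ be obtained from $\omega$ by conditioning on $\zeta_n>0$ and on $\zeta_n\le0$. Both are spread. Let $v'$ and $v''$ be the corresponding conditional means of $x\xi$. Each mean occurring in $\Psi(\omega)$ is the convex combination, with weights $p$ and $1-p$, of the means for $\omega'$ and $\omega''$. Hence
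\[
p(1-p)\|v'-v''\|^2\le p\Psi(\omega')+(1-p)\Psi(\omega'')-\Psi(\omega)\le\delta^2 .
\]
It follows that $\lim_U\IE|\zeta_n|=2p(1-p)\ip{v'-v'',[\eta_n]}\le\delta$, which proves the claim.

The sequences $\omega$ chosen in this way form a net indexed by the pairs $(\Xi,\delta)$. Pass to a subnet along which the means of $g_i(\omega)$ converge weakly, call the limits $Q_i$, and apply Lemma~\ref{lem:mix}.
\end{proof}

\section{Products of random elements and their entropy}\label{sec:proof}

We turn to the proof of Theorem~\ref{thm:C}. Fix $K$ and put $\Omega_n=B_H(Kr_n)$. Since the sequence $r_n$ was arbitrary, it suffices to show that
\begin{equation}\label{eq:goal}
\lim_U\frac{\log|\Omega_n|}{\log V_n}\le1 .
\end{equation}
Choose an integer $m>8c^2K^2$ and put $\ve=2K/m$. Then $2mc^2\ve^2<1$, and in particular $c\ve<1$. After discarding finitely many $n$, we can cut geodesics to obtain maps $g_1,\dots,g_m\colon\Omega_n\to B_H(\ve r_n)$ such that
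\[
z=g_m(z)\cdots g_1(z)\qquad\text{for all }z\in\Omega_n .
\]
Let $Q_1,\dots,Q_m$ be given by Lemma~\ref{lem:pieces}. Let $\cS$ be the set of all finite products, including the empty one, of projections $a^{-1}\Pi a$ with $a\in\cG$.

\begin{proposition}\label{prop:passage}
There are $A_0,\dots,A_m\in\cS$ such that
\[
\ip{A_mQ_m\cdots A_1Q_1A_0f,f}>0 .
\]
\end{proposition}

\begin{proof}
Put $\cH_0=\cspan\cS f$ and $\cH_i=\cspan\cS Q_i\cH_{i-1}$. Let $E_i$ be the orthogonal projection onto $\cH_i$, and let $u_i=E_if$. The subspace $\cH_i$ is invariant under the self-adjoint operators $a^{-1}\Pi a$, so $E_i$ commutes with them. By Lemma~\ref{lem:key}, for every $h\in\cB(\ve)$ we have
\[
\ip{hu_{i-1},f}=\|u_{i-1}\|^2+\ip{u_{i-1},h^{-1}f-f}\ge\|u_{i-1}\|^2-c^2\ve^2 .
\]
Choosing for $h_n$ the worst element of $B_H(\ve r_n)$, we see that the same lower bound holds when $h$ is replaced by the mean of any $g_i(\omega)$. Hence it holds for $Q_i$. The vector $v=Q_iu_{i-1}$ lies in $\cH_i$ and $\|v\|\le\|u_{i-1}\|$, so
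\[
\|u_i\|^2\ge2\ip{v,u_i}-\|v\|^2=2\ip{v,f}-\|v\|^2\ge\|u_{i-1}\|^2-2c^2\ve^2 .
\]
As $u_0=f$, we get $\|u_m\|^2\ge1-2mc^2\ve^2>0$. Thus $f$ is not orthogonal to $\cH_m$, and one of the inner products in the statement is non-zero. It is positive because all the operators are monotone.
\end{proof}

Note that $a^{-1}\Pi a=R^*R$ for $R=\Pi a$. Inserting identity operators where necessary, we write the product from Proposition~\ref{prop:passage} in the alternating form
\[
T_M(R_{M-1}^*R_{M-1})T_{M-1}\cdots(R_1^*R_1)T_1 .
\]
Here each $R_j$ is either $1$ or $\Pi a_j$ with $a_j\in\cG$. The list $T_1,\dots,T_M$ consists of $Q_1,\dots,Q_m$, in this order, interspersed with identities. Put $R_0=R_M=1$ and $W_j=R_jT_jR_{j-1}^*$. Then $W_j$ and $W_j^*$ are monotone contractions, and
\begin{equation}\label{eq:W}
\ip{W_M\cdots W_1f,f}>0 .
\end{equation}

By a \emph{path} we mean a finite nearest neighbor path in $\{0,1,\dots,M\}$ which starts at $0$. It is \emph{closed} if it ends at $0$. Attach $W_j$ to a step from $j-1$ to $j$, and $W_j^*$ to a step from $j$ to $j-1$. For a path $\gamma$, let $W_\gamma$ be the product of the operators attached to its steps, written from right to left.

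\begin{lemma}\label{lem:loops}
For every closed path $\gamma$ one has $\ip{W_\gamma f,f}>0$.
\end{lemma}

\begin{proof}
Put $p_j=W_j\cdots W_1f$ and $q_j=W_{j+1}^*\cdots W_M^*f$. Say that a vector $\phi\ge0$ is \emph{good at $j$} if $\phi\wedge p_j\wedge q_j\ne0$. By \eqref{eq:lattice} this is equivalent to $\ip{\phi\wedge p_j,q_j}>0$, and also to $\ip{\phi\wedge q_j,p_j}>0$. By monotonicity,
\begin{align*}
\ip{(W_{j+1}\phi)\wedge p_{j+1},q_{j+1}}&\ge\ip{W_{j+1}(\phi\wedge p_j),q_{j+1}}=\ip{\phi\wedge p_j,q_j},\\
\ip{(W_j^*\phi)\wedge q_{j-1},p_{j-1}}&\ge\ip{W_j^*(\phi\wedge q_j),p_{j-1}}=\ip{\phi\wedge q_j,p_j}.
\end{align*}
So a step in either direction takes good vectors to good vectors. By \eqref{eq:W}, the vector $f=p_0$ is good at $0$. Hence so is $W_\gamma f$, and in particular $(W_\gamma f)\wedge f\neq0$.
\end{proof}

We write $\Ent$ for Shannon entropy. For a random element $x$ we put
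\[
\ent(x)=\lim_U\frac{\Ent(x_n)}{\log V_n}.
\]
Multiplying by an independent random element does not decrease this quantity.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix an integer $J\ge1$. Define $\ell_0=0$ and $\ell_{k+1}=2(\ell_k+M)+1$, and put $L=\ell_J+M$. By Lemma~\ref{lem:loops} there is $\kappa>0$ such that $\ip{W_\gamma f,f}\ge2\kappa$ for all closed paths of length at most $L$.

\emph{Step 1: replacing operators by random elements.}
For $\Xi$ and $\delta$ to be specified, take $y$ from Corollary~\ref{cor:Pi} and $\omega$ from Lemma~\ref{lem:pieces}. Let $x_j=ya_j$ if $R_j=\Pi a_j$, and $x_j=e$ if $R_j=1$. Let $t_j\colon\Omega_n\to H$ be the map $g_i$ if $T_j$ is the entry $Q_i$ of the list, and the constant $e$ otherwise. Then
\begin{equation}\label{eq:straight}
z=t_M(z)\cdots t_1(z)\qquad(z\in\Omega_n).
\end{equation}
Put $w_j=x_j\,t_j(\omega)\,x_{j-1}^{-1}$, with the three factors sampled independently. For a path $\gamma$, let $Z_\gamma$ be obtained from $W_\gamma$ by replacing each $W_j$ with an independent copy of $w_j$, and each $W_j^*$ with an independent copy of $w_j^{-1}$.

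Write each $W_\gamma$, for $\gamma$ of length at most $L$, as a word in the letters $Q_i$, $Q_i^*$, $\Pi$ and $a_j^{\pm1}$. Let $\Xi$ consist of all vectors which appear when these words are applied to $f$ letter by letter. Note that $\Delta(a,a;\xi)=0$ for $a\in\cG$. By \eqref{eq:product}, we can take $\delta$ so small that $\Delta(Z_\gamma,W_\gamma;f)\le\kappa/(JL)$ for all these $\gamma$.

\emph{Step 2: bounding the entropy along paths.}
Let $\gamma$ be closed, of length at most $L$. By Markov's inequality,
\[
\lim_U\IP\bigl(\ip{Z_{\gamma,n}f_n,f_n}<\kappa\bigr)\le\frac1{JL}.
\]
Outside this event, $Z_{\gamma,n}$ takes at most $V_n/\kappa$ values, by \eqref{eq:trap}. Altogether it takes at most $(2N^2V_n)^L$ values, by \eqref{eq:csc}, where $N$ is the number of values of $y_n$. Neither $\kappa$ nor $N$ depends on $n$, and $V_n\to\infty$. Therefore
\[
\ent(Z_\gamma)\le1+1/J .
\]
Every path of length at most $\ell_J$ extends to a closed path of length at most $L$, so it satisfies the same bound.

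Let $\theta_k$ be the maximum of $\ent(Z_\gamma)$ over paths of length at most $\ell_k$. Then $0=\theta_0\le\dots\le\theta_J\le1+1/J$. Hence there is $k<J$ with
\[
\theta_{k+1}-\theta_k\le2/J .
\]

\emph{Step 3: removing the insertions.}
Take a path attaining $\theta_k$. For $j=0,\dots,M$, extend it to a path $\gamma_j$ of length at most $\ell_k+M$ which ends at $j$. Put $Y_j=x_j^{-1}Z_{\gamma_j}$, where all the $x_j$, all the $Z_{\gamma_j}$, and $\omega$ are independent. Then $\ent(Y_j)\ge\theta_k$. Using the same $\omega$ for all $j=1,\dots,M$, define
\[
D_j=Y_j^{-1}\,t_j(\omega)\,Y_{j-1}=Z_{\gamma_j}^{-1}\bigl(x_jt_j(\omega)x_{j-1}^{-1}\bigr)Z_{\gamma_{j-1}} .
\]
The law of $D_j$ is that of $Z_\gamma$, where $\gamma$ follows $\gamma_{j-1}$, steps to $j$, and returns along $\gamma_j$. This path has length at most $\ell_{k+1}$, so $\ent(D_j)\le\theta_{k+1}$.

By \eqref{eq:straight} we have $\omega=Y_MD_M\cdots D_1Y_0^{-1}$. Moreover $Y_j=t_j(\omega)Y_{j-1}D_j^{-1}$. Thus the tuple $(Y_0,Y_M,D_1,\dots,D_M)$ determines the tuple $(\omega,Y_0,\dots,Y_M)$, whose entries are independent. It follows that
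\[
\ent(\omega)+\sum_{j=0}^M\ent(Y_j)\le\ent(Y_0)+\ent(Y_M)+\sum_{j=1}^M\ent(D_j).
\]
All terms on the right are finite, so
\[
\ent(\omega)\le M\theta_{k+1}-(M-1)\theta_k\le1+\frac{2M}J .
\]
Since $\omega$ is spread, $\ent(\omega)$ equals the left side of \eqref{eq:goal}. The number $M$ does not depend on $J$, so letting $J\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\section{Return probabilities and Assouad--Nagata dimension}\label{sec:appl}

We use Theorem~\ref{thm:C} in the following form.

\begin{corollary}\label{cor:main}
Suppose that $\liminf_{r\to\infty}r^{-1}\log V(r)<\infty$, and let $H\le G$ be a finitely generated subgroup of exponential growth. Then there is a Euclidean action of $G$ in which $H$ has no fixed point, and a finite index subgroup of $H$ maps onto $\IZ$.
\end{corollary}

\begin{proof}
The assumption implies that $G$ is amenable. There are $C,\tau>0$ such that $\log V(r)\le Cr$ for arbitrarily large $r$, and $\log|B_H(r)|\ge\tau r$ for all large $r$. So the conclusion of Theorem~\ref{thm:C} fails for $K>C/\tau$, which gives the action. The image of $H$ in the isometry group is infinite, since finite groups have fixed points. It is also finitely generated, linear and amenable, hence virtually solvable by the Tits alternative \cite{Ti}. Every infinite finitely generated virtually solvable group has a finite index subgroup which maps onto $\IZ$.
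\end{proof}

The passage from return probabilities to $V$ is standard.

\begin{lemma}\label{lem:return}
If $n\ge1$ and $\mu^{*2n}(e)\ge2\exp(-\rho)$, then $V\bigl(\sqrt{n/(4\rho)}\bigr)\le4\exp(\rho)$.
\end{lemma}

\begin{proof}
Let $\nu=(\delta_e+\mu)/2$ and $u_k=\nu^{*k}$. The sequence $\mu^{*2k}(e)$ is non-increasing, so the binomial expansion gives $\|u_n\|^2=\nu^{*2n}(e)\ge\frac12\mu^{*2n}(e)\ge\exp(-\rho)$. By the spectral theorem $\|u_k\|^2$ is log-convex in $k$, and $\|u_0\|=1$. Hence $\|u_{n+1}\|^2\ge(1-\rho/n)\|u_n\|^2$. Convolution by $\nu$ has spectrum in $[0,1]$, so
\[
\cE(u_n)=2\ip{u_n-u_{n+1},u_n}\le2\bigl(\|u_n\|^2-\|u_{n+1}\|^2\bigr)\le\frac{2\rho}n\|u_n\|^2 .
\]
Put $t=\|u_n\|^2/4$ and $\phi=(u_n-t)_+$. Then $|\supp\phi|\le1/t$ and $\cE(\phi)\le\cE(u_n)$. Since $\phi^2\ge u_n^2-2tu_n$, we also have $\|\phi\|^2\ge\|u_n\|^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
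Lemma~\ref{lem:return} with $\rho=(C+1)n^{1/3}$ shows that the assumption of Corollary~\ref{cor:main} holds.
\end{proof}

Recall that a graph has \emph{finite Assouad--Nagata dimension} if there are $d$ and $C$ with the following property. For every $r\ge1$, the vertices can be partitioned into cells of diameter at most $Cr$, colored with $d+1$ colors, so that distinct cells of one color are more than $r$ apart. The second assertion of the next lemma is due to Erschler and Mitrofanov \cite{EM}, and the proof is an adaptation of theirs.

\begin{lemma}\label{lem:AN}
Let $G$ be amenable. If $G$ admits a regular map to a connected graph of bounded degree and finite Assouad--Nagata dimension, then $\log V(r)=O(r)$. If $G$ itself has finite Assouad--Nagata dimension, then it satisfies \eqref{eq:star}.
\end{lemma}

\begin{proof}
Composing with inversion, we may use the right-invariant word metric on $G$. Let $r$ be a positive integer. Pulling back a partition of the target, we get a partition of $G$ into cells of cardinality $\exp(O(r))$, with $d+1$ colors, such that distinct cells of one color are more than $2r$ apart.

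Take a non-empty finite set $F$ with $|B_G(r)F|\le2|F|$. Some color covers at least $|F|/(d+1)$ points of $F$. The intersections of $F$ with the cells of this color have disjoint $r$-neighborhoods, all contained in $B_G(r)F$. So one of these intersections, say $A$, is non-empty and satisfies $|B_G(r)A|\le2(d+1)|A|$.

The function $\phi=(r-\operatorname{dist}(\cdot,A))_+$ has $\|\phi\|^2\ge r^2|A|$ and $\cE(\phi)\le(d+1)|A|$. Its support has cardinality $\exp(O(r))$, which proves the first assertion. If the map is the identity of $G$, the support has diameter $O(r)$, and a right translate of $\phi$ gives \eqref{eq:star}.
\end{proof}

The Corollary stated in the introduction follows from Lemma~\ref{lem:AN} and Corollary~\ref{cor:main}.

For Theorem~\ref{thm:B} we need one Euclidean action which accounts for all the others. A cocycle $b$ of an orthogonal representation is \emph{harmonic} if $\sum_s\mu(s)b(s)=0$. Its \emph{dimension} is that of the invariant subspace spanned by $b(G)$. Let $\Sigma_b$ be the projection of $\sum_s\mu(s)\,b(s)\otimes b(s)$ onto the invariant vectors of the tensor square, viewed as a positive semidefinite operator which commutes with the representation. We use the following result of Erschler and Ozawa \cite[Theorem 2.4]{EO}: if $\mu(e)>0$, and $b$ is harmonic with $\sum_s\mu(s)\|b(s)\|^2=1$, then
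\begin{equation}\label{eq:EO}
\lim_{n\to\infty}\IE\Bigl|\frac{\|b(X_n)\|^2}n-1\Bigr|^2=2\Tr(\Sigma_b^2).
\end{equation}

\begin{lemma}\label{lem:dim}
If $G$ satisfies \eqref{eq:star}, then the dimensions of its finite-dimensional harmonic cocycles are bounded.
\end{lemma}

\begin{proof}
Replacing $\mu$ by $(\delta_e+\mu)/2$ affects neither \eqref{eq:star} nor harmonicity, so we assume $\mu(e)\ge1/2$. Let $\mu_*$ be the least non-zero value of $\mu$. Let $b$ be a harmonic cocycle of dimension $d\ge1$, and restrict the representation to the span of $b(G)$.

For the projection $P$ onto any invariant subspace we have $\Tr(P\Sigma_b)=\sum_s\mu(s)\|Pb(s)\|^2$. Applied to the kernel of $\Sigma_b$, this shows that $\Sigma_b$ is invertible. Replacing $b$ by $(d\Sigma_b)^{-1/2}b$, we may assume that $\Sigma_b$ is $1/d$ times the identity. Then $\sum_s\mu(s)\|b(s)\|^2=1$, the limit in \eqref{eq:EO} is $2/d$, and $\|b(g)\|^2\le|g|_G^2/\mu_*$.

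By \eqref{eq:star} there is $C$ such that, for arbitrarily large $r$, some unit vector $\phi$ supported in $B_G(r)$ has $\cE(\phi)\le C/r^2$. Put $n=\lceil8r^2/\mu_*\rceil$. By Jensen's inequality for the spectral measure of $\phi$,
\[
(1-C/r^2)^n\le\IE\ip{X_n\phi,\phi}\le\IP(|X_n|_G\le2r)\le\IP\bigl(\|b(X_n)\|^2\le n/2\bigr).
\]
Letting $r\to\infty$ and using \eqref{eq:EO} with Chebyshev's inequality, we get $\exp(-8C/\mu_*)\le8/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:AN} we may assume \eqref{eq:star}. Since balls grow at most exponentially, the assumption of Corollary~\ref{cor:main} holds. By Lemma~\ref{lem:dim} there is a finite-dimensional harmonic cocycle $b$ of maximal dimension. Let $N$ be the kernel of the associated Euclidean action on the span of $b(G)$.

Let $b'$ be any finite-dimensional harmonic cocycle. The projection from the span of $(b\oplus b')(G)$ to the span of $b(G)$ is onto, and hence injective by maximality. So $b'$ vanishes on $N$. Every cocycle of a finite-dimensional orthogonal representation is the sum of a harmonic cocycle and a coboundary (see \cite[Section 2]{EO}). Thus $N$ has a fixed point in every Euclidean action of $G$. By Corollary~\ref{cor:main}, all finitely generated subgroups of $N$ have subexponential growth.

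The group $G/N$ is an amenable group of Euclidean isometries, so it is virtually solvable \cite{Ti}. The closure of its linear part is then a virtually solvable compact Lie group, whose identity component is a torus. Hence $G/N$ is virtually metabelian.

If $G$ has no subgroup of intermediate growth, then $N$ is locally virtually nilpotent by Gromov's theorem \cite{Gro}, and $G$ is elementary amenable. Conversely, an elementary amenable group has no subgroup of intermediate growth \cite{Ch}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:A} applies to other exponents. Let $0<\alpha\le1$. If $\log|B_H(r)|\ge\tau r^\alpha$ for some $\tau>0$ and all large $r$, and $\mu^{*2n}(e)\ge\exp(-Cn^{\alpha/(\alpha+2)})$ for infinitely many $n$, then $H$ has no fixed point in some Euclidean action of $G$.
\end{remark}

\begin{remark}
We do not know whether $V$ can be replaced by the usual F{\o}lner function in Theorem~\ref{thm:C}. An element of length $\ve r$ can move the normalized indicator of a F{\o}lner set by $\sqrt\ve$ rather than by $\ve$, and the quadratic gain of Lemma~\ref{lem:key} is then lost.
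\end{remark}

\end{document}
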